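# The stable solitary waves of the KP-I equation on the cylinder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all orbitally stable finite-energy travelling waves of the KP-I equation on $\mathbb R\times\mathbb T$, for every velocity at which the quadratic part of the action is coercive. They are the line solitons of at most critical speed and the lump chains, straight or oblique, with one lump per period. Each is the unique global minimizer, up to translation, of a conserved functional at fixed mass. For the critical line soliton we show that the optimal modulus of stability is $\delta^{1/4}$.

## 1. Introduction

### Setting

We write the KP-I equation as
$$u_t+u_{xxx}+6uu_x-3v_y=0,\qquad v_x=u_y,\qquad (x,y)\in\mathbb R\times\mathbb T,\quad \mathbb T=\mathbb R/2\pi\mathbb Z.\tag{1.1}$$
The function $2\sqrt3\,u(3^{-3/4}t,3^{-1/4}x,y)$ solves the equation in the form used in [RT, Y]. A speed $c$ here corresponds to $c/\sqrt3$ there.

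The energy space $X$ consists of the real functions with $\|u\|^2=\int(u^2+u_x^2+v^2)<\infty$, where $v=\partial_x^{-1}u_y$. Let $X^\infty=\{u:\partial_x^ju\in X\text{ for all }j\}$, and
$$M=\int u^2,\qquad P=\int uv,\qquad N=\int u^3,\qquad E=\int(u_x^2+3v^2)-2N .$$
By Robert's theorem [R, Theorem 1.1], data in $X^\infty$ have a unique solution in $C(\mathbb R;X^\infty)$, and this flow extends continuously to $X$ and conserves $M$ and $E$.

The flow also conserves $P$. Indeed, for an $X^\infty$ solution and a Fourier cutoff $\Pi$, we have $\frac d{dt}\int u\,\Pi v=6\int u^2\,\Pi u_y$. This tends to $0$ as $\Pi\to I$, and the general case follows by continuity.

A *wave with velocity* $(c,d)$ is a profile $u\in X$ of a solution $u(x-ct,y-dt)$, that is, a critical point of
$$S_c=E+cM+dP=q_c-2N,\qquad q_c(u)=\int(u_x^2+3v^2+cu^2+d\,uv).$$
We omit $d$ from the notation. The velocity is *admissible* if
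$$c>c_0(d):=\max\Big\{0,\ \max_{r>0}\big(|d|r-3r^2-r^{-2}\big)\Big\}.$$
This is the condition that $q_c$ be coercive. For $|d|\le4$, and in particular for $d=0$, it just means $c>0$.

Let $\mathcal O(u)$ be the set of translates of $u$. A wave $u$ is *stable* if for every $\varepsilon>0$ there is $\delta>0$ such that every solution with $\|U(0)-u\|<\delta$ satisfies $\operatorname{dist}_X(U(t),\mathcal O(u))<\varepsilon$ for all $t\ge0$.

The *line soliton* $Q_\kappa=2\kappa^2\operatorname{sech}^2(\kappa x)$ has velocity $(4\kappa^2,d)$ for every $d$. For an integer $n\ge1$ and $p=\alpha+i\beta$ with $\alpha>0$ and $|p|^2<n$, the *lump chain* [Zai, LGZZ] is
$$Z_{n,p}=2\partial_x^2\log\big(\cosh\alpha x+b\cos(\beta x+ny)\big),\qquad b=\Big(\frac{\alpha^2(n^2-|p|^4)}{n^2\alpha^2+\beta^2|p|^4}\Big)^{1/2}.$$
Its velocity is determined by
$$cp+idn=p^3+3n^2/p.\tag{1.2}$$
The Zaitsev solitons $Z(a)$, $0<a<1$, of [Y] correspond to $n=1$ and $p=\sqrt{1-a^2}$. We call the chains with $\beta\neq0$ *oblique*. They are not Galilean images of straight chains, because the Galilean symmetry of KP-I does not act on the cylinder.

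### Previous results

Rousset and Tzvetkov [RT] proved that $Q_\kappa$ is stable for $\kappa<1$ and unstable for $\kappa>1$. The instability goes back to Zakharov [Zak], and Robert [R] extended the stability to all data in $X$. Yamazaki [Y] proved stability of the critical soliton $Q_1$ and of $Z(a)$ for small $a$.

Liu and Wei [LW] proved that all straight Zaitsev solitons are nondegenerate and have Morse index one, and deduced the stability of the lump on $\mathbb R^2$. Combined with [GSS] and a computation of the mass, their result gives another route to the stability of the straight family. Liu, Wei and Yang [LWY] proved that the lump is the unique ground state on $\mathbb R^2$. The instability of straight chains under perturbations of longer period, and exact solutions describing their splitting, appear in the physics literature [Bu, PS, LGZZ].

### New results

**Theorem 1.**

(a) *The line solitons $Q_\kappa$ with $0<\kappa\le1$ and all the chains $Z_{1,p}$ with $\operatorname{Re}p>0$, $|p|<1$ are stable.*

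(b) *Every nonzero wave with admissible velocity that is not a translate of one of these is unstable.*

*In particular, for each $c>0$ there is exactly one stable nonzero wave with velocity $(c,0)$, up to translation.*

For admissible $(c,d)$, let $\Phi_{c,d}=Q_{\sqrt c/2}$ if $c+d^2/4\le4$. Otherwise let $\Phi_{c,d}$ be the unique chain $Z_{1,p}$ with velocity $(c,d)$; see Lemma 2.3.

**Theorem 2.** *Let $(c,d)$ be admissible.*

(a) *Every nonzero wave $u$ with velocity $(c,d)$ satisfies $M(u)\ge M(\Phi_{c,d})$, with equality only on $\mathcal O(\Phi_{c,d})$. If $c+d^2/4\le4$, then $u$ is a translate of the line soliton.*

(b) *For fixed $d$, the map $c\mapsto M(\Phi_{c,d})$ is an increasing bijection from $(c_0(d),\infty)$ onto $(0,\infty)$. The minimizers of $E+dP$ on $\{u\in X:M(u)=M(\Phi_{c,d})\}$ are exactly the translates of $\Phi_{c,d}$.*

For $d=0$ this gives the sharp energy inequality on the cylinder: for $\lambda>0$,
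$$M(u)=\tfrac{32\pi}3\big(\lambda^{3/2}-(\lambda-1)_+^{3/2}\big)\ \Longrightarrow\ E(u)\ge-\tfrac{128\pi}5\big(\lambda^{5/2}-(\lambda-1)_+^{5/2}\big).\tag{1.3}$$

**Theorem 3.** *There is $C>0$ such that, for all small $\delta>0$,*
$$C^{-1}\delta^{1/4}\le\sup_{\|U(0)-Q_1\|\le\delta}\ \sup_{t\ge0}\ \operatorname{dist}_X\big(U(t),\mathcal O(Q_1)\big)\le C\delta^{1/4}.$$

To my knowledge, the stability of the oblique chains, the classification in Theorem 1(b), and Theorems 2 and 3 are new. We do not classify waves with non-admissible velocity.

The main step is Proposition 4.1: every nonzero wave is obtained from a wave of smaller mass by adding one line soliton or one chain. Its proof uses the third-order Lax operator of the Boussinesq equation [DTT], as [LWY] does in the plane. On the cylinder, periodicity in $y$ forces the transmission coefficient to be rational.

Besides standard analysis, we use only Robert's theorem and, for Theorem 3, one coercivity estimate from [Y]. Throughout, $\epsilon$ denotes a small positive decay rate.

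## 2. The Darboux transformation and the explicit waves

Put $H=\partial_x^2+u$ and $B=4\partial_x^3+6u\partial_x+3u_x-3iv$. If $v_x=u_y$, then
$$[\partial_y-iH,\ \partial_t+B]=i\,(u_t+u_{xxx}+6uu_x-3v_y).\tag{2.1}$$
The next lemma is the classical binary Darboux transformation [MS].

**Lemma 2.1.** *Let $(u,v)$ be a smooth real solution of (1.1), bounded with all its derivatives. Let $\psi$, not necessarily periodic, solve*
$$\psi_y=iH\psi,\qquad\psi_t=-B\psi,\tag{2.2}$$
*and decay exponentially with its derivatives as $x\to-\infty$, locally uniformly in $(t,y)$. Let $\sigma\ge0$ and suppose $\theta=\sigma+\int_{-\infty}^x|\psi|^2>0$. Then*
$$\tilde u=\mathcal D(u;\sigma,\psi):=u+2(\log\theta)_{xx},\qquad\tilde v=v+2(\log\theta)_{xy}$$
*solve (1.1), and $\psi/\theta$ solves (2.2) for $(\tilde u,\tilde v)$.*

*Proof.* From (2.2),
$$\theta_x=|\psi|^2,\qquad\theta_y=i(\bar\psi\psi_x-\psi\bar\psi_x),\qquad-\theta_t=F(\psi):=4(\bar\psi\psi_{xx}+\psi\bar\psi_{xx}-|\psi_x|^2)+6u|\psi|^2 .$$
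Hence $\Gamma:=2\theta_x\psi_x-(\theta_{xx}-i\theta_y)\psi=0$, and
$$\Lambda:=-\theta_t+2\theta_{xxx}-6u\theta_x-6i\theta_{xy}=12\bar\psi\psi_{xx}.$$
Expanding the derivatives gives
$$\theta^2(\partial_y-i\tilde H)\frac\psi\theta=i\Gamma=0,\qquad\theta^2(\partial_t+\tilde B)\frac\psi\theta=\frac{6\theta_x}\theta\Gamma+\Lambda\psi-12\theta_x\psi_{xx}=0 .$$
By (2.1), $(\tilde u,\tilde v)$ solves (1.1) on the closure of $\{\psi\ne0\}$. Off that set $\theta$ is locally constant, so $(\tilde u,\tilde v)=(u,v)$. ∎

Let $e_k=e^{kx+ik^2y}$. For an exponential function $e$, we write $f\approx e$ at $\pm\infty$ if there is a constant $\gamma\neq0$, the *coefficient*, such that $f/e-\gamma$ and all its derivatives are $O(e^{-\epsilon|x|})$ as $x\to\pm\infty$, locally uniformly in $y$. We call $\psi\ne0$ a *Bloch function* with multiplier $\mu$ if $T\psi:=\psi(\cdot,\cdot+2\pi)=\mu\psi$.

**Remark 2.2.** Whenever we use Lemma 2.1, $\psi$ is a Bloch function, with $|\mu|=1$ if $\sigma>0$, and at each end $\psi\approx e_k$ for some $k\notin i\mathbb R$. At each end we then have $\theta\approx|e_k|^2$ or $\theta\approx1$. So $\tilde u-u$ and $\tilde v-v$ are periodic and decay exponentially with all their derivatives.

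If $\psi$ depends continuously in $C^\infty_{\rm loc}$ on parameters and these asymptotics are locally uniform, then $\tilde u-u$ is continuous in the parameters with values in $X^\infty$. In particular, the solutions we construct lie in $C(\mathbb R;X^\infty)$ and are given by Robert's flow.

For $u=0$, system (2.2) has the solutions $\psi_k=e^{-4k^3t}e_k$. For any $(c,d)$,
$$\psi_k=e^{-\ell(k)t}e_k(x-ct,y-dt),\qquad\ell(k):=4k^3-idk^2-ck .$$
If $p=k_1-k_2\ne0$ and $n=k_1^2-k_2^2$ is real, then
$$k_{1,2}=\tfrac12\Big(\frac np\pm p\Big),\qquad\operatorname{Re}k_{1,2}=\frac{\operatorname{Re}p}2\Big(\frac n{|p|^2}\pm1\Big),\qquad\ell(k_1)-\ell(k_2)=p^3+\frac{3n^2}p-cp-idn .\tag{2.3}$$
Thus the chain parameters $(n,p)$ correspond exactly to the pairs with $\operatorname{Re}k_1>\operatorname{Re}k_2>0$ and $k_1^2-k_2^2\in\mathbb Z$. We call these *chain pairs*. Condition (1.2) says that $\ell(k_1)=\ell(k_2)$.

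Evaluating the integral shows that $\mathcal D(0;0,\gamma_1\psi_{k_1}+\gamma_2\psi_{k_2})$ is a moving translate of $Z_{n,p}$ when $\gamma_1\gamma_2\ne0$; here $b=2\sqrt{\operatorname{Re}k_1\operatorname{Re}k_2}/|k_1+\bar k_2|$. Likewise $\mathcal D(0;\sigma,\gamma\psi_\kappa)$ is a moving translate of $Q_\kappa$ when $\sigma>0$ and $\gamma\ne0$.

Let $\rho_*=\sqrt c/2$ if $\Phi_{c,d}$ is a line soliton, and $\rho_*=\operatorname{Re}p$ if $\Phi_{c,d}=Z_{1,p}$.

**Lemma 2.3.**

(i) *For $n=1$, (1.2) defines a bijection from $\{\operatorname{Re}p>0,\ |p|<1\}$ onto the admissible velocities with $c+d^2/4>4$.*

(ii) *If $Z_{n,p}$ has velocity $(c,d)$, then $c+d^2/4>4n$ and $\operatorname{Re}p<\sqrt c/2$. If $Z_{n',p'}$ has the same velocity and $n'>n$, then $\operatorname{Re}p'>\operatorname{Re}p$.*

(iii) *For fixed $d$, the map $c\mapsto\Phi_{c,d}\in X$ is continuous, and $C^1$ away from $c=4-d^2/4$. The function $m(c):=\frac{8\pi}3c\rho_*$ increases strictly from $0$ to $\infty$ on $(c_0(d),\infty)$.*

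*Proof.* With $R=|p|^2$, (1.2) reads
$$c=4\alpha^2+3(n^2/R-R),\qquad dn=-2\beta(3n^2/R-R).\tag{2.4}$$

(i) Fix $d$ and let $n=1$. Then $R$ determines $\beta$, and
$$4\alpha^2=4R-\frac{d^2}{(3/R-R)^2},\qquad c=g(R):=R+\frac3R-\frac{d^2}{(3/R-R)^2}.$$
The condition $\alpha^2>0$ is $|d|<2(3-R^2)/\sqrt R$, and the right side decreases from $\infty$ to $4$ on $(0,1]$. So $R$ ranges over an interval $(0,R_d)$, on which $g'<0$, and $g(0^+)=\infty$.

If $|d|\le4$, then $R_d=1$ and $g(1)=4-d^2/4$. If $|d|>4$, then $\alpha=0$ at $R_d$ and $g(R_d)=3(1/R_d-R_d)$. This equals $c_0(d)$, because the concave function defining $c_0(d)$ is critical at $r=R_d^{-1/2}$.

(ii) The chain $Z_{1,p/\sqrt n}$ has velocity $(c/n,d/\sqrt n)$, so $c+d^2/4>4n$ by (i). Put $A=\alpha^2$, $s=A/R\in(0,1]$, $W=n^2/R$ and $Y=W-R\in(0,W)$. Then (2.4) gives
$$c=4A+3Y,\qquad d^2=4(1-s)\frac{(2W+Y)^2}W,\qquad n^2=\frac As\Big(\frac As+\frac{c-4A}3\Big).$$
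In particular $4A<c$. Suppose a second chain with the same velocity has $A'\le A$, so that $Y'\ge Y$. We show $n'\le n$.

If $s'\ge s$, this follows because the third expression decreases in $s$ and increases in $A\in(0,c/4)$. If $s'<s$, the second identity forces $W'<W$, because $(2W+Y)^2/W$ increases in both variables on $\{W>Y>0\}$. Then $R'=W'-Y'<R$, and $n'^2=W'R'<n^2$.

(iii) The regularity and the limits follow from the formulas in (i). Indeed, for $|d|<4$ we have $b\to0$ and $4\alpha^2-c\to0$ as $R\to1$. For $|d|\ge4$ we have $\alpha\to0$ as $R\to R_d$. As $R\to0$ we have $c\alpha\sim3R^{-1/2}$.

Monotonicity is clear for line solitons. For chains, differentiating (1.2) gives $G\,dp/dc=-p$, where $G=c+3(p^{-2}-p^2)$. Hence $d(cp)/dc=3(p^{-1}-p^3)/G$, and
$$|G|^2\frac{d(c\alpha)}{dc}=3c\alpha\,(R^{-1}-\alpha^2+3\beta^2)+9\alpha\,|p^{-2}-p^2|^2>0 .\qquad∎$$

## 3. The spectral problem of a wave

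In Sections 3 and 4 we fix an admissible velocity $(c,d)$.

### Decay

The weight $\omega=1+|\xi|+|n/\xi|$ of $X$ dominates $(1+|\xi|+|n|)^{1/2}$, and the set $\{\omega\le r\}\subset\mathbb R\times\mathbb Z$ has measure $O(r^3)$. Hence $X\subset H^{1/2}$ and, by Hausdorff–Young, $X\subset L^s$ for $2\le s<6$.

The form $q_c$ has symbol $\chi/\xi^2$, where
$$\chi(\xi,n)=\xi^4+c\xi^2+dn\xi+3n^2 .$$
Taking $r=|n/\xi|$ in the definition of $c_0$ shows $q_c\ge(c-c_0)M$. Also $\|u\|^2\le q_c(u)+C_dM(u)$. So $q_c$ is coercive and $\chi\simeq\xi^4+\xi^2+n^2$.

**Lemma 3.1.** *If $u$ is a wave, then $u$ and $v$ are smooth and decay exponentially in $x$ with all their derivatives. The number $\rho(u)=\frac14\int_{\mathbb R}u\,dx$ is independent of $y$, and*
$$M(u)=\tfrac{8\pi}3\,c\,\rho(u).\tag{3.1}$$

*Proof.* We have $u=K(u^2)$ and $v=K_1(u^2)$, where $K$ and $K_1$ have the bounded symbols $3\xi^2/\chi$ and $3n\xi/\chi$. Let $\mathcal H^j$ be the Sobolev space with weight $(1+\xi^2+|n|)^j$. For $j\ge1$ it is an algebra, since the reciprocal of the weight is square integrable. Also $K$ maps $\mathcal H^j$ to $\mathcal H^{j+1}$. Starting from $u^2\in L^2$, we get $u,v\in H^\infty$.

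Both symbols extend holomorphically to a strip $|\operatorname{Im}\xi|\le\epsilon$, with bounds uniform in $n$. For $n=0$ they are $3/(\xi^2+c)$ and $0$. For $n\neq0$ the bound $|\chi|\gtrsim|\xi|^4+n^2$ persists in a thin strip. So $K$ and $K_1$ are bounded on $L^2_\epsilon=L^2(\cosh(2\epsilon x)\,dx\,dy)$.

For large $x_0$, the map $f\mapsto K(1_{|x|>x_0}uf)$ has norm at most $1/2$ on both $L^2$ and $L^2_\epsilon$. Since $K(1_{|x|\le x_0}u^2)\in L^2_\epsilon$, a Neumann series gives $u\in L^2_\epsilon$, and then $v\in L^2_\epsilon$. Interpolation with $H^\infty$ gives the decay of all derivatives.

The relation $u_y=v_x$ shows that $\rho$ is independent of $y$. The $y$-average of the equation is $-\langle u\rangle''+c\langle u\rangle=3\langle u^2\rangle$. Integrating it in $x$ gives (3.1). ∎

In particular $\rho(\Phi_{c,d})=\rho_*$ and $M(\Phi_{c,d})=m(c)$.

### Joint eigenfunctions

For a wave $u$, let
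$$L=B-c\partial_x-idH=\ell(\partial_x)+6u\partial_x+3u_x-3iv-idu,$$
$$V_z=V_z(u)=\{\phi\in C^\infty(\mathbb R^2):\ \phi_y=iH\phi,\ L\phi=z\phi\}.$$
Then $\phi\in V_z$ if and only if $e^{-zt}\phi(x-ct,y-dt)$ solves (2.2).

By (2.1), $\partial_y-iH$ commutes with $L$. So on solutions of $L\phi=z\phi$, the equation $\phi_y=iH\phi$ reduces to a linear ODE in $y$ for the Cauchy data $\vec\phi=(\phi,\phi_x,\phi_{xx})$. Thus $V_z$ has dimension three, and we identify it with $\mathbb C^3$ through $\vec\phi(0,0)$. We have
$$\vec\phi_x=\mathsf A\vec\phi,\qquad\vec\phi_y=\mathsf B\vec\phi .$$
The matrices $\mathsf A,\mathsf B$ are polynomial in $z$. As $|x|\to\infty$ they converge exponentially to the companion matrix $\mathsf A_0$ of $\ell-z$ and to $i\mathsf A_0^2$.

Call the solutions of $\ell(k)=z$ the *roots of $z$*. Their real parts sum to zero. A root is *top* if its real part is maximal among the roots, and *bottom* if it is minimal.

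The shift $T$ acts on $V_z$. Its matrix in the Cauchy data at $(x,0)$ tends to $e^{2\pi i\mathsf A_0^2}$ as $x\to\infty$. Hence its eigenvalues are the numbers $\mu(k)=e^{2\pi ik^2}$, where $k$ runs over the roots.

We use the standard conjugation lemma (see [MZ]). For $z$ near any $z_0$, the $x$-system at $y=0$ has fundamental matrices $(I+\Theta_\pm)e^{x\mathsf A_0}$, holomorphic in $z$, with $\Theta_\pm=O(e^{-\epsilon|x|})$ uniformly as $x\to\pm\infty$. To see this at $+\infty$, one solves
$$\Theta'-[\mathsf A_0,\Theta]=(\mathsf A-\mathsf A_0)(I+\Theta).$$
Choose a small $\epsilon$ such that $\operatorname{ad}\mathsf A_0(z_0)$ has no eigenvalue of real part $-\epsilon$. The left side then has a bounded right inverse on $e^{-\epsilon x}L^\infty(x_0,\infty)$, holomorphic in $z$ and uniform in $x_0$. A Neumann series converges for large $x_0$.

Using also the $y$-system, we obtain locally holomorphic isomorphisms $J_\pm:V_z(0)\to V_z(u)$ such that
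$$J_\pm f-f=O\big(e^{-\epsilon|x|}\,|\vec f(x,0)|\big)\quad\text{as }x\to\pm\infty,\tag{3.2}$$
with all derivatives, locally uniformly in $y$ and $z$. The space $V_z(0)$ is spanned by the $e_k$ and, at multiple roots, by their $k$-derivatives. So every nonzero $\phi\in V_z$ has a nonzero *leading term* at $\pm\infty$, with an exponentially smaller error. It is the part of $J_\pm^{-1}\phi$ whose exponents have the largest, respectively smallest, real part that occurs.

**Lemma 3.2.** *Distinct roots of $z$ with the same multiplier have different real parts. If $\phi\in V_z$ is a Bloch function with multiplier $\mu$, then $\phi\approx e_{k_\pm}$ at $\pm\infty$ for some roots with $\mu(k_\pm)=\mu$.*

*Proof.* If $k^2-k'^2=n\in\mathbb Z$ and $k-k'=i\xi$ with $\xi\in\mathbb R\setminus\{0\}$, then (2.3) gives $\chi(\xi,n)=0$, which is impossible.

A leading term of $\phi$ is also a Bloch function with multiplier $\mu$, so it involves only one root $k$. If $k$ is a multiple root, then $k\ne0$ because $\ell'(0)=-c$. Hence $\mu'(k)\neq0$, and $T$ is a single Jordan block on the span of $e_k$ and its $k$-derivatives. In every case the leading term is a multiple of $e_k$. ∎

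### The transmission coefficient

Call $z$, and its roots, *regular* if $T$ has three distinct eigenvalues on $V_z$. The other values of $z$ are the zeros of an entire function, the discriminant. They are countable by (2.3), so they form a discrete set.

For regular $k$, Lemma 3.2 gives a unique Bloch function $\phi_k\in V_{\ell(k)}$ with $\phi_k\approx e_k$ at both ends and coefficient $1$ at $-\infty$. Let $\tau(k)\ne0$ be its coefficient at $+\infty$. The function $\tau$ is holomorphic on the regular set, since simple eigenvectors and $J_\pm$ are locally holomorphic. Since $\operatorname{tr}\mathsf A=\operatorname{tr}\mathsf A_0$, comparing Wronskians at $\pm\infty$ gives
$$\prod_{\ell(k)=z}\tau(k)=1\qquad(z\text{ regular}).\tag{3.3}$$

Put $f^\sharp(x,y)=\overline{f(-x,-y)}$. Then $u^\sharp$ is a wave with the same velocity and mass, and $\sharp$ maps $V_z(u)$ to $V_{-\bar z}(u^\sharp)$. Also $e_k^\sharp=e_{-\bar k}$, so $\sharp$ exchanges top and bottom roots, and
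$$\tau_{u^\sharp}(-\bar k)=1/\overline{\tau_u(k)}.\tag{3.4}$$
The waves $Q_\kappa$ and $Z_{n,p}$ are fixed by $\sharp$.

**Lemma 3.3.**

(i) *Let $k_0$ be a top root. For $k$ near $k_0$, the function $f_k:=J_-e_k$ is a Bloch function with multiplier $\mu(k)$, and $\tau$ is meromorphic near $k_0$. If $k_0$ is a simple root, then $\tau$ is holomorphic near $k_0$, and $\tau(k)$ is the $e_k$-coordinate of $J_+^{-1}f_k$.*

(ii) *The function $\tau$ is rational, and $\tau(k)=1-2\rho(u)/k+O(k^{-2})$ as $k\to\infty$.*

*Proof.* (i) By (3.2), $Tf_k-\mu(k)f_k=O(e^{(\operatorname{Re}k+\epsilon)x})$ at $-\infty$. For $k$ near $k_0$, every root of $\ell(k)$ has real part less than $\operatorname{Re}k+\epsilon$. So this element of $V_{\ell(k)}$ has no leading term, and it vanishes.

Thus $f_k=\phi_k$ for regular $k$, and
$$\tau(k)=\frac1{\ell'(k)}\Big[\frac{\ell(\partial_x)-\ell(k)}{\partial_x-k}\,J_+^{-1}f_k\Big](0,0).$$
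The bracket is holomorphic near $k_0$, which proves (i).

(ii) Let $k=k_1$ be a large regular top root, and let $k_2,k_3$ be the other roots. At $y=0$ write $\vec\phi_k=e^{kx}\sum_j\zeta_j(x)(1,k_j,k_j^2)$. Then
$$\zeta_j'=(k_j-k)\zeta_j-\frac1{\ell'(k_j)}\sum_l(6uk_l+3u_x-3iv-idu)\,\zeta_l,\qquad\zeta(-\infty)=(1,0,0).$$
Here $\operatorname{Re}(k_j-k)\le0$, $|k_j|\simeq|k|$ and $|\ell'(k_j)|\simeq|k|^2$. Duhamel's formula and Gronwall's inequality give $\zeta=(1,0,0)+O(1/|k|)$, uniformly in $x$. Hence $\zeta_1'=-u/(2k)+O(|k|^{-2}e^{-\epsilon|x|})$, and
$$\tau(k)=\zeta_1(+\infty)=1-2\rho(u)/k+O(k^{-2}).$$
By (3.4), $\tau\to1$ along large bottom roots too. By (3.3), $\tau\to1$ along all large regular $k$.

Now let $z_0$ be non-regular. By (i) and (3.4), for regular $z$ near $z_0$ the values $|\tau|^{\pm1}$ at the top and bottom roots are bounded by a negative power of $|z-z_0|$. By (3.3) the same holds at the remaining root. So $\tau$ is meromorphic on $\mathbb C$ and tends to $1$ at infinity. It is therefore rational. ∎

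## 4. Decomposition of a wave

**Proposition 4.1.** *Let $u\ne0$ be a wave with admissible velocity $(c,d)$, and let $\kappa=\sqrt c/2$. Then $u$ or $u^\sharp$ equals $\mathcal D(w;\sigma,\varphi)$, where $w$ is a wave with the same velocity, possibly zero, and $\varphi\in V_z(w)$ is a Bloch function. Moreover, one of the following holds.*

* **(L)** *$\sigma>0$, $z=\ell(\kappa)$, $\varphi\approx e_\kappa$ at both ends, and $\rho(u)=\rho(w)+\kappa$.*
* **(C)** *$\sigma=0$, $z=\ell(k_1)=\ell(k_2)$ for a chain pair $(k_1,k_2)$, $\varphi\approx e_{k_2}$ at $-\infty$, $\varphi\approx e_{k_1}$ at $+\infty$, and $\rho(u)=\rho(w)+\operatorname{Re}(k_1-k_2)$.*

*If $w=0$, then $u$ is a translate of $Q_\kappa$ in case (L), and of the corresponding chain in case (C).*

*Proof.* **Step 1: a zero of $\tau$ at a simple top root.** By (3.1), $\rho(u)>0$. So the rational function $\tau$ is not constant, and it has a finite zero. By (3.3), another root of the same $z$ is a pole.

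Whether $z$ has two or three distinct roots, one of these two points is a simple root that is top or bottom. After replacing $u$ by $u^\sharp$ if necessary, it is a top root $k_1$. By Lemma 3.3(i) it is not a pole, so $\tau(k_1)=0$.

Let $\phi=f_{k_1}$. Then $\phi\approx e_{k_1}$ at $-\infty$. By Lemmas 3.2 and 3.3(i), $\phi\approx e_{k_2}$ at $+\infty$, where $k_1^2-k_2^2\in\mathbb Z$ and $\operatorname{Re}k_2<\operatorname{Re}k_1$. Since the real parts of the roots sum to zero, $\operatorname{Re}k_1>0$.

**Step 2: the possible exponents.** We have
$$2\operatorname{Re}z\,|\phi|^2=2\operatorname{Re}(\bar\phi L\phi)=\partial_x\mathcal G,\qquad\mathcal G=F(\phi)-c|\phi|^2-id(\bar\phi\phi_x-\phi\bar\phi_x).$$
Suppose $\operatorname{Re}k_2\le0$. Then $z\in i\mathbb R$. This follows by integrating the identity if $\operatorname{Re}k_2<0$, and from $z=\ell(k_2)$ if $\operatorname{Re}k_2=0$. Since $\ell(-\bar k)=-\overline{\ell(k)}$, the roots are $k_1$, $-\bar k_1$ and an imaginary number. All three are simple.

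If $k_2$ were the imaginary root, $\mathcal G$ would be independent of $x$, with limit $0$ at $-\infty$ and a nonzero multiple of $\ell'(k_2)$ at $+\infty$. This is impossible, so $k_2=-\bar k_1$. Then $k_1^2-\bar k_1^2\in\mathbb Z\cap i\mathbb R$, so $k_1$ is real, and $\operatorname{Re}\ell(k_1)=0$ gives $k_1=\kappa$.

Thus either $(k_1,k_2)=(\kappa,-\kappa)$ or $(k_1,k_2)$ is a chain pair.

**Step 3: removal.** Let $\theta=\int_{-\infty}^x|\phi|^2>0$. Apply Lemma 2.1 to $e^{-zt}\phi(x-ct,y-dt)$. It shows that $\tilde u=u+2(\log\theta)_{xx}$ is a wave with velocity $(c,d)$, and that $\tilde\phi=\phi/\theta$ is a Bloch function in $V_{-\bar z}(\tilde u)$. Moreover,
$$\frac1\theta=\sigma+\int_x^\infty|\tilde\phi|^2,\qquad\sigma=\frac1{\theta(+\infty)}.$$

If $(k_1,k_2)=(\kappa,-\kappa)$, then $\sigma>0$, and the formula for $\theta_y$ shows that $\sigma$ is independent of $y$. In this case $\tilde\phi\approx e_{-\kappa}$ at both ends. For a chain pair, $\sigma=0$, and $\tilde\phi\approx e_{-\bar k_1}$ at $-\infty$ and $\tilde\phi\approx e_{-\bar k_2}$ at $+\infty$.

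Set $w=\tilde u^\sharp$ and $\varphi=\tilde\phi^\sharp$. Then $u^\sharp=\mathcal D(w;\sigma,\varphi)$, with the stated asymptotics. Integrating in $x$ gives the formulas for $\rho$.

Finally, suppose $w=0$. The asymptotics force $\varphi=\gamma e_\kappa$ in case (L), and $\varphi=\gamma_1e_{k_1}+\gamma_2e_{k_2}$ with $\gamma_1\gamma_2\neq0$ in case (C). ∎

**Proof of Theorem 2(a).** By (3.1), $\rho(w)\ge0$, with equality only if $w=0$. By Lemma 2.3(ii), the increment $\rho(u)-\rho(w)$ is at least $\rho_*$, with equality only when the added line soliton or chain is $\Phi_{c,d}$. This gives the inequality and its equality case.

If $c+d^2/4\le4$, only case (L) occurs. By induction on the integer part of $\rho/\kappa$, either $w=0$ or $w$ is a translate of $Q_\kappa$. In the second case, Lemma 2.1 shows that $e_\kappa/(1+\gamma e^{2\kappa x})\in V_{\ell(\kappa)}(w)$ for some $\gamma>0$. The roots of $\ell(\kappa)$ are $\kappa$, $id/4$ and $-\kappa$, so any two elements that are $\approx e_\kappa$ at $-\infty$ are proportional. Hence $\varphi$ decays at $+\infty$, contradicting (L). So $w=0$. ∎

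## 5. Minimization and stability

Fix $d$, and write $\Phi_c=\Phi_{c,d}$ and $c_0=c_0(d)$. For $c>c_0$ set
$$I(c)=\inf\{q_c(u):N(u)=1\}>0,\qquad D(c)=(I(c)/3)^3 .$$
Then
$$q_c(u)\ge3D(c)^{1/3}N(u)_+^{2/3}\qquad(u\in X).\tag{5.1}$$
Steps 1 and 4 below follow the usual concentration-compactness scheme [CL, dBS].

**Step 1: minimizing sequences for $I(c)$ are precompact up to translation.** Such a sequence $u_j$ is bounded. Summing the embedding $H^{1/2}\subset L^3$ over the cylinders $C_l=[l,l+1]\times\mathbb T$ gives
$$1\le C\|u_j\|^2\sup_l\|u_j\|_{L^3(C_l)}.$$
This embedding is compact on each $C_l$. So after translating and passing to a subsequence, $u_j\rightharpoonup u\ne0$, with
$$q_c(u_j)=q_c(u)+q_c(u_j-u)+o(1),\qquad1=N(u)+N(u_j-u)+o(1).$$
Therefore $I\ge q_c(u)+I\,(1-N(u))_+^{2/3}$. Since $q_c(u)>0$ and $q_c(u)\ge I\,N(u)_+^{2/3}$, strict concavity of $s^{2/3}$ forces $N(u)=1$. Then $q_c(u_j-u)\to0$.

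If $u$ is a minimizer, we call $D(c)^{1/3}u$ a *ground state*. By the Lagrange multiplier rule it is a wave with velocity $(c,d)$.

**Step 2: the ground states are the translates of $\Phi_c$.** Every wave satisfies $q_c=3N$. Hence $D_*(c):=S_c(\Phi_c)=N(\Phi_c)$, and (5.1) gives $0<D\le D_*$. Since $\Phi_c$ is a critical point of $S_c$, Lemma 2.3(iii) shows that $D_*$ is $C^1$, with $D_*'=m$.

Interpolating $L^3$ between $L^2$ and $L^5$ gives
$$\|\Phi_c\|^2\le3N(\Phi_c)+C_d\,m(c)\le C\,m(c)^{2/3}\|\Phi_c\|^{5/3}+C_d\,m(c).$$
So $\Phi_c\to0$ in $X$ and $D_*(c)\to0$ as $c\downarrow c_0$.

The function $I$ is an infimum of affine functions, so it is concave and locally Lipschitz. Where it is differentiable, $I'(c)=M(u)$ for every minimizer $u$. Equivalently, $D'(c)$ is the mass of every ground state. By Theorem 2(a), $D'\ge m=D_*'$ almost everywhere.

Thus $D-D_*$ is nondecreasing and nonpositive, and it tends to $0$ at $c_0$. So $D=D_*$. In particular $D$ is differentiable everywhere, and every ground state has mass $m(c)$. By Theorem 2(a), it is a translate of $\Phi_c$.

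**Step 3: proof of Theorem 2(b).** Put $D(c_0)=0$. Then $D$ is an increasing bijection from $[c_0,\infty)$ onto $[0,\infty)$. Given $u\in X$, define $c'$ by $D(c')=N(u)_+$. Then $S_{c'}(u)\ge D(c')$. This follows from (5.1) if $N(u)>0$, and from $q_{c_0}\ge0$ otherwise. Hence
$$S_c(u)-D(c)\ge\int_c^{c'}\big(m(s)-M(u)\big)\,ds.\tag{5.2}$$
If $M(u)=m(c)$, the right side is nonnegative, because $m$ is strictly increasing. If moreover $S_c(u)=D(c)$, then $c'=c$ and equality holds in (5.1), so $u$ is a ground state. Together with Lemma 2.3(iii), this proves Theorem 2(b).

For $d=0$, parametrize the whole branch by $k_1=\sqrt\lambda$ and $k_2=\sqrt{(\lambda-1)_+}$. Then $\rho_*=k_1-k_2$ and $c\rho_*=4(k_1^3-k_2^3)$. Integrating $dE=-c\,dM$ from $\lambda=0$ gives (1.3).

**Step 4: proof of Theorem 1(a).** Let $U_j(0)\to\Phi_c$, let $t_j\in\mathbb R$ be arbitrary, and put $u_j=U_j(t_j)$. By conservation, $M(u_j)\to m(c)$ and $S_c(u_j)\to D(c)$. Since $m$ is strictly increasing, (5.2) forces $c_j'\to c$. So $N(u_j)\to D(c)$ and $q_c(u_j)\to3D(c)$.

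Thus $u_j/N(u_j)^{1/3}$ is a minimizing sequence for $I(c)$. Steps 1 and 2 give $\operatorname{dist}_X(u_j,\mathcal O(\Phi_c))\to0$, which is stability. By Lemma 2.3(i), every wave listed in Theorem 1(a) is some $\Phi_{c,d}$. ∎

## 6. Instability: proof of Theorem 1(b)

Suppose that suitable translates of a solution $U(t)$ converge in $L^2_{\rm loc}$ to $\hat w$ as $t\to+\infty$. Weak limits of translates of $u$ lie in $\mathcal O(u)\cup\{0\}$, so
$$\liminf_{t\to+\infty}\operatorname{dist}_X(U(t),\mathcal O(u))\ge\operatorname{dist}_{L^2}\big(\hat w,\mathcal O(u)\cup\{0\}\big).\tag{6.1}$$
It suffices to find such solutions with $U(0)\to u$ and the right side bounded below. The symmetry $U\mapsto U(-t,-x,-y)$ turns backward instability of $u$ into forward instability of $u^\sharp$.

By Proposition 4.1 there are three cases. The first two use the exact solutions of [Zak, PS, LGZZ].

### Case 1: $u=Q_\kappa$ with $\kappa>1$

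Let $k_1=\kappa$, $k_2=\sqrt{\kappa^2-1}$, and
$$U=\mathcal D(0;1,\sqrt{2\kappa}\,\psi_{k_1}+s\psi_{k_2}),\qquad s\neq0.\tag{6.2}$$
By Remark 2.2, $U(0)\to Q_\kappa$ as $s\to0$. In the frame moving with speed $4(k_1^2+k_1k_2+k_2^2)$, the functions $\psi_{k_1}$ and $\psi_{k_2}$ have the same time factor, which grows exponentially. The constant $1$ in $\theta$ becomes negligible. So $U(t)$ converges locally in this frame to a translate of $Z_{1,k_1-k_2}$. This limit depends on $y$, so the right side of (6.1) is positive and independent of $s$.

### Case 2: $u=Z_{n,p}$ with $n\ge2$

Write the chain pair as $k_1=\sqrt\lambda$, $k_2=\sqrt{\lambda-n}$, and put $k_*=\sqrt{\lambda-1}$, using principal roots. Their real parts satisfy $a_1>a_*>a_2>0$. Let
$$U=\mathcal D(0;0,\psi_{k_1}+s\psi_{k_*}+\psi_{k_2}),\qquad s\ne0 .$$
As $s\to0$, $U(0)$ tends to a translate of $u$.

In the frame of the chain with pair $(k_1,k_*)$, the first two terms have the same time factor. Relative to it, the time factor of the third term has modulus $e^{\omega t}$. Since the three squares have the same imaginary part, $\omega=0$ exactly when the three points $(\operatorname{Re}k,\operatorname{Re}k^3)$ are collinear.

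With $2h=\operatorname{Im}\lambda$, these points lie on the graph of $a\mapsto a^3-3h^2/a$. Its second divided difference at them is
$$a_1+a_*+a_2-\frac{3h^2}{a_1a_*a_2},$$
which is strictly increasing in $\operatorname{Re}\lambda$. So $\omega\ne0$ after an arbitrarily small real change of $\lambda$.

In one time direction, $U(t)$ then converges locally in this frame to a translate of $Z_{1,k_1-k_*}$. This chain is at a positive $L^2$ distance from the $2\pi/n$-periodic functions, uniformly under small changes of $\lambda$. Since $u^\sharp=u$, either time direction proves instability.

### Case 3: $w\ne0$ in Proposition 4.1

We prove instability in both time directions, so we may assume $u=\mathcal D(w;\sigma,\varphi)$. We work in the frame moving with velocity $(c,d)$. All spectral objects now refer to $w$.

Suppose $g\in V_{\ell(k)}(w)$ is a Bloch function with $g\approx e_k$ at both ends and $\operatorname{Re}k>0$. By Lemma 2.1, $\hat w=\mathcal D(w;0,g)$ is a wave with velocity $(c,d)$, and $\rho(\hat w)=\rho(w)$. By (3.1), $0<M(\hat w)=M(w)<M(u)$. So for this $\hat w$, and also for $\hat w=w$, the right side of (6.1) is at least
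$$\min\{\|w\|_{L^2},\ \|u\|_{L^2}-\|w\|_{L^2}\}>0 .$$
It remains to construct solutions that start arbitrarily close to $u$ and have local limits of this kind as $t\to\pm\infty$.

**Type (L).** Here $\kappa$ is the only top root and is simple, $\varphi=\gamma f_\kappa$, and $\tau(\kappa)\ne0$. By Lemma 3.3(i), $f_k\approx e_k$ at both ends, uniformly for real $k$ near $\kappa$. For $k\ne\kappa$ put
$$U=\mathcal D(w;\sigma,\gamma e^{-\ell(k)t}f_k).$$
Then $U(0)\to u$ as $k\to\kappa$. Since $\operatorname{Re}\ell(k)=4k^3-ck\ne0$, the two local limits of $U(t)$ are $w$ and $\mathcal D(w;0,f_k)$.

**Type (C).** The third root has negative real part, so the three roots of $z$ have distinct real parts. For $z'$ near $z$, let $k_j(z')$ be their holomorphic continuations, and put $\mu_j=\mu(k_j(z'))$ and $h_j=J_-e_{k_j(z')}$. Comparing leading terms at $-\infty$ gives
$$Th_1=\mu_1h_1,\qquad Th_2=\mu_2h_2+\nu(z')h_1,$$
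with $\nu$ holomorphic.

At $z'=z$ we have $\mu_1=\mu_2$, and the Bloch function $\varphi$ is a combination of $h_1$ and $h_2$ with nonzero $h_2$-coordinate. So $\nu(z)=0$. The zero of $\mu_1-\mu_2$ at $z$ is simple, because
$$\frac{\ell'(k_1)}{k_1}-\frac{\ell'(k_2)}{k_2}=(k_1-k_2)\Big(12+\frac c{k_1k_2}\Big)\neq0 .$$
Here we used that $k_1k_2$ is not a negative number. Therefore
$$g_{k_2(z')}:=h_2+\frac\nu{\mu_2-\mu_1}\,h_1$$
defines a holomorphic family of Bloch functions $g_k$ for $k$ near $k_2$, with $g_k\approx e_k$ uniformly at $-\infty$.

For $z'\ne z$ the value $z'$ is regular, so $g_k=\phi_k\approx e_k$ at $+\infty$. Hence $J_+^{-1}g_k$ has no component along the top exponential. By continuity this also holds at $k=k_2$. So $g_k$ and its derivatives are $O(|e_k|)$ at $+\infty$, uniformly in $k$. The asymptotics of $\varphi$ now give
$$\varphi=\gamma_1f_{k_1}+\gamma_2g_{k_2},\qquad\gamma_1\gamma_2\,\tau(k_1)\ne0 .$$

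By (2.3) and the open mapping theorem, there are chain pairs $(k_1',k_2')$ arbitrarily close to $(k_1,k_2)$, with the same $n$, such that $\operatorname{Re}\ell(k_1')\ne\operatorname{Re}\ell(k_2')$. Necessarily $k_j'\ne k_j$ for $j=1,2$. Put
$$U=\mathcal D\big(w;0,\ \gamma_1e^{-\ell(k_1')t}f_{k_1'}+\gamma_2e^{-\ell(k_2')t}g_{k_2'}\big).$$
The two terms have the same multiplier. At $t=0$ their sum is $\approx e_{k_2'}$ at $-\infty$ and $\approx e_{k_1'}$ at $+\infty$, uniformly in the pair. By Remark 2.2, $U(0)\to u$ as $(k_1',k_2')\to(k_1,k_2)$.

In each time direction one term dominates. The two local limits are $\mathcal D(w;0,f_{k_1'})$ and $\mathcal D(w;0,g_{k_2'})$, and both are of the required kind. This completes the proof of Theorem 1. ∎

## 7. The critical line soliton: proof of Theorem 3

Take $d=0$. For small $\mathbf b=(b_1,b_2)\in\mathbb R^2$, put $p=(1-|\mathbf b|^2)^{1/4}$ and
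$$Z_{\mathbf b}=2\partial_x^2\log(\cosh px+b_1\cos y+b_2\sin y).$$
This is a translate of $\Phi_{c_{\mathbf b}}$, where $c_{\mathbf b}=p^2+3p^{-2}$. The map $\mathbf b\mapsto Z_{\mathbf b}\in X$ is smooth, and with $f=(\operatorname{sech}x)''$,
$$Z_{\mathbf b}=Q_1+2f\,(b_1\cos y+b_2\sin y)+O(|\mathbf b|^2).\tag{7.1}$$
Moreover,
$$c_{\mathbf b}-4=\frac{(1-p^2)(3-p^2)}{p^2}\simeq|\mathbf b|^2,\qquad m(c_{\mathbf b})-m(4)=\frac{8\pi}3\,\frac{(1-p)^2(p^2+2p+3)}p\simeq|\mathbf b|^4.\tag{7.2}$$

**Lower bound.** Choose $\kappa>1$ with $\kappa-1\simeq\delta$ and $\|Q_\kappa-Q_1\|\le\delta/2$. For small $s$, the solution (6.2) satisfies $\|U(0)-Q_1\|\le\delta$. Its local limit is a translate of $Z_{\mathbf b}$ with $p=\kappa-\sqrt{\kappa^2-1}$. Thus $1-p\simeq\delta^{1/2}$ and $|\mathbf b|\simeq\delta^{1/4}$. By (7.1), the $L^2$ distance from $Z_{\mathbf b}$ to the $y$-independent functions is $\gtrsim|\mathbf b|$. Now apply (6.1) with $u=Q_1$.

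**Upper bound.** We use the following estimate, which is [Y, Lemma 2.2] at the critical soliton, in our scaling:
$$q_4(\eta)-6\int Q_1\eta^2\gtrsim\|\eta\|^2\qquad\text{if }\eta\in X\text{ is }L^2\text{-orthogonal to }Q_1,\ Q_1',\ f\cos y,\ f\sin y .$$
Splitting off the $Q_1$-component and using continuity in $\mathbf b$, we find $\nu_0>0$ such that
$$q_{c_{\mathbf b}}(\eta)-6\int Z_{\mathbf b}\eta^2\ge\nu_0\|\eta\|^2-C(\eta,Z_{\mathbf b})_{L^2}^2\tag{7.3}$$
for all small $\mathbf b$ and all $\eta$ orthogonal to $Q_1'$, $f\cos y$ and $f\sin y$.

Let $\|U(0)-Q_1\|\le\delta$ and fix $t$. By Theorem 1(a), the distance from $U(t)$ to $\mathcal O(Q_1)$ tends to $0$ with $\delta$, uniformly in $t$. By (7.1) and the implicit function theorem, an $x$-translate of $U(t)$ equals $Z_{\mathbf b}+\eta$, where $|\mathbf b|+\|\eta\|$ is small and $\eta$ satisfies the three orthogonality conditions.

Conservation of mass and (7.2) give
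$$2(\eta,Z_{\mathbf b})_{L^2}=M(U)-m(c_{\mathbf b})-M(\eta)=O(\delta+|\mathbf b|^4+\|\eta\|^2).$$
Expanding $S_{c_{\mathbf b}}$ at its critical point $Z_{\mathbf b}$ and using (7.3), we get
$$S_{c_{\mathbf b}}(U(t))\ge D(c_{\mathbf b})+\tfrac{\nu_0}2\|\eta\|^2-C(\delta^2+|\mathbf b|^8).$$
On the other hand, $Q_1$ is a critical point of the conserved functional $S_4$, so
$$S_{c_{\mathbf b}}(U(t))\le D(4)+C\delta^2+(c_{\mathbf b}-4)\big(m(4)+C\delta\big).$$
Finally, (7.2) gives
$$D(c_{\mathbf b})-D(4)-(c_{\mathbf b}-4)m(4)=\int_4^{c_{\mathbf b}}\big(m(s)-m(4)\big)\,ds\simeq|\mathbf b|^6 .$$
Combining the three estimates and absorbing $|\mathbf b|^8$, we obtain
$$|\mathbf b|^6+\|\eta\|^2\le C(\delta^2+\delta|\mathbf b|^2).$$
By Young's inequality, $|\mathbf b|\lesssim\delta^{1/4}$ and $\|\eta\|\lesssim\delta^{3/4}$. With (7.1), this gives $\operatorname{dist}_X(U(t),\mathcal O(Q_1))\lesssim\delta^{1/4}$. ∎
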